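\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\FM}{\mathbb{F}}
\newcommand{\PM}{\mathbb{P}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\ic}{\mathbf{IC}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\FC}{\mathcal{F}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}

\title{On the torsion primes of Schubert singularities of a given dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how quickly torsion primes appear in the local integral
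intersection cohomology of Schubert varieties, as a function of the
dimension $d$ of the singularity. Every prime up to $d^{cd}$ occurs in type
$A$, and at most $d^{Cd}$ primes occur in all finite types together. We also
show that, for almost all $p$, the first errors in Lusztig's character formula
in characteristic $p$ occur at a length difference of order exactly
$\log p/\log\log p$. The idea is to realise an arbitrary product of
linear forms on $(\PM^1)^n$ inside the Euler class of the normal bundle to a
fibre, and then to choose the forms so that they cut out a surface whose
discriminant is divisible by $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex algebraic variety and let $\ic(X,\ZM)$ be its integral
intersection cohomology complex. The torsion in the stalk and costalk of this
complex at a point depends only on the singularity of $X$ transverse to the
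stratum through that point. For an isolated singularity it is torsion in the
cohomology of the link. The most basic invariant of a singularity is its
dimension, and one may ask how much torsion there is room for in a given
dimension.

For arbitrary varieties there is no limit. Schubert varieties are much more
rigid, and their torsion governs the characters of reductive groups in
positive characteristic. Let $x \le w$ be elements of a finite Weyl group. The
transverse slice $\Sigma_{x,w}$ to the cell of $x$ in the Schubert variety
$\ov{X}_w$ has dimension $\ell(w)-\ell(x)$. We call it a \emph{Schubert
singularity}. We say that $p$ is a \emph{torsion prime} of $\Sigma_{x,w}$, or
of the pair $(x,w)$, if the stalk or costalk of $\ic(\ov{X}_w,\ZM)$ at $x$ has
$p$-torsion. We study the following form of \cite[Question 1.1]{W1}.

\begin{question}\label{q}
Let $\mathcal{T}(d)$ be the set of torsion primes of all Schubert
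singularities of dimension at most $d$, in all finite types and ranks. How
large is $\mathcal{T}(d)$, and which primes does it contain?
\end{question}

Here is some background.
\begin{enumerate}
\item Braden found $2$-torsion for $GL_8$ \cite{WB}, and Polo showed that
every prime occurs in type $A$ (see \cite{W1}). Williamson \cite{W1,W2} proved
that torsion primes grow at least exponentially in the rank. The
singularities in \cite{W1} have dimension at most twice the rank, so this also
gives exponential growth in $d$.
\item Goertzen, Lacabanne, Tubbenhauer and Vaz \cite{GLTV} showed that every
prime $p$ occurs in rank $O(\log p)$, and that almost all primes need rank at
least of order $\sqrt{\log p}$. Baine and Tubbenhauer \cite{BT} showed that a
fixed prime occurs in almost all Schubert varieties of large rank. We know of
no earlier result in which the upper and lower bounds for the growth of
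torsion primes agree.
\item It matters that the Weyl groups are finite. The affine Grassmannian of
$PGL_2$ contains all Kleinian singularities of type $A$, so there every prime
occurs in dimension two.
\end{enumerate}

We answer Question \ref{q} up to the constant in the exponent.

\begin{thm}\label{thm:intro}
There are constants $c,C>0$ such that, for all large $d$:
\begin{enumerate}
\item every prime $p \le d^{cd}$ is a torsion prime of a Schubert singularity
of dimension at most $d$ in the flag variety of $GL_d$;
\item the set $\mathcal{T}(d)$ has at most $d^{Cd}$ elements.
\end{enumerate}
\end{thm}

Thus the smallest Schubert singularity with $p$-torsion has dimension
$O(\log p/\log\log p)$ for every large $p$, and for almost all $p$ this is its
true order of magnitude.

There is a counterpart in representation theory. Let $\mathbf{G}$ be a simple
and simply connected group over $\ov{\FM}_p$ with Coxeter number $h<p$. For a
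dominant weight $\lambda = w\cdot 0$ in the orbit of $0$ under the affine Weyl
group, write the character of the simple module in terms of Weyl characters:
\[
\operatorname{ch} L(\lambda) = \sum_{\mu} a_{\mu,\lambda}\, \chi(\mu).
\]
Suppose that $\lambda$ is in \emph{Jantzen's region}, that is,
$\langle \lambda+\rho,\alpha^\vee\rangle \le p(p-h+2)$ for all roots $\alpha$.
For dominant $\mu = y\cdot 0$, Lusztig's formula \cite{L} predicts that
\begin{equation}\label{eq:lcf}
a_{\mu,\lambda} = (-1)^{\ell(w)-\ell(y)} P_{w_0y,w_0w}(1).
\end{equation}
Call $\ell(w)-\ell(y)$ the \emph{depth} of this prediction. Let $D(p)$ be the
least depth of a false prediction, over all $\mathbf{G}$ with $h<p$.

\begin{thm}\label{thm:lusztig}
There are constants $c,C>0$ such that
\[
c\,\frac{\log p}{\log\log p} \;\le\; D(p) \;\le\; C\,\frac{\log p}{\log\log p}.
\]
The upper bound holds for all large primes. The lower bound holds for all but
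$O(\sqrt{Y})$ of the primes $p \le Y$.
\end{thm}

We add a few comments on what these theorems do and do not say.
\begin{enumerate}
\item The lower bound in Theorem \ref{thm:lusztig} is a positive result on
Lusztig's conjecture. It holds for all groups at once under the hypothesis
$p>h$, with no enormous bound depending on the root system. The upper bound
shows that it is optimal up to a constant.
\item Theorem \ref{thm:intro}(1) is superexponential in the rank as well as in
the dimension. We only prove optimality in the dimension.
\item Theorem \ref{thm:intro}(2) bounds the number of torsion primes. For the
largest of them our proof gives only $\exp(d^{Cd})$. This is why we cannot
remove the exceptional primes from Theorem \ref{thm:lusztig}.
\end{enumerate}

\subsection{Main theorem}
The torsion comes from a general construction. Let
\[
R = \ZM[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2) = H^*((\PM^1)^n,\ZM).
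\]
Let $\lambda_1,\dots,\lambda_m \in R$ be linear forms with non-negative integer
coefficients. The \emph{weight} $r_i$ of $\lambda_i$ is the sum of its
coefficients. We assume that all $r_i \ge 2$ and that every variable occurs in
some form.

\begin{thm}\label{thm:main}
Suppose that $p>\max r_i$ and that $R/(\lambda_1\cdots\lambda_m)$ has
$p$-torsion. Put $d = 2\sum r_i^2$. Then $p$ is a torsion prime of a Schubert
singularity of dimension at most $d$ in the flag variety of $GL_d$.
\end{thm}

Two features of this statement are important.
\begin{enumerate}
\item There is no condition, such as planarity, on which variables occur in
which forms. A system of $n$ forms of bounded weight can therefore carry about
$n\log n$ bits of information, while $d = O(n)$.
\item If $m=n$ then the torsion subgroup has order the permanent of the matrix
of coefficients (when this is non-zero). This corresponds to the $1\times1$
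intersection forms of \cite{W1}. The permanent is at most $\prod r_i$, which is
only exponential in $d$. To go further we take $m=n-2$. The forms then cut out
a surface, and we use the determinant of its intersection form.
\end{enumerate}

\subsection{Sources of the ideas}
Detecting torsion by the Euler class of the normal bundle to a smooth fibre is
the method of Braden, Polo and Williamson \cite{WB,W1}. In \cite{GLTV} a
prescribed integer is obtained, from its binary expansion, as a count of
orientations of a planar graph. The encoding of computations by permanents
goes back to Valiant \cite{V}, and Lemma \ref{lem:yao} is due to Yao
\cite{Yao}. The reduction of a short Bruhat interval to a group of small rank
comes from Dyer \cite{Dy}, Billey--Braden \cite{BB} and Woo \cite{Woo}.
Exceptional primes were bounded by estimating determinants by Fiebig
\cite{Fi}, and a lower bound for almost all primes, in terms of the rank,
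appears in \cite{GLTV}.

\section{Notation}\label{sec:not}

\emph{Flag varieties:} Varieties are complex and carry the classical topology,
and dimensions are complex dimensions. In \S\ref{sec:parity} and
\S\ref{sec:count} a flag variety may be $G/B$ for a connected reductive group
$G$ with maximal torus $T$, or the affine flag variety of $G$, or its affine
Grassmannian $\Gr_G$. We write $X_w$ for a Schubert cell, $\ell(w)$ for its
dimension and $w$ for its $T$-fixed point. For $x\le w$, the slice
$\Sigma_{x,w}$ is the intersection of $\ov{X}_w$ with the opposite cell through
$x$. An open neighbourhood of $x$ in $\ov{X}_w$ is isomorphic, as a stratified
variety, to $X_x\times\Sigma_{x,w}$. Hence $\Sigma_{x,w}$ is irreducible and
determines the torsion primes of $(x,w)$. It is contracted to $x$ by a
one-parameter group.

\emph{Forms:} A map or bilinear form of free modules of finite rank over $\ZM$
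or $\ZM_p$ \emph{degenerates at $p$} if its rank modulo $p$ is less than its
rank in characteristic zero. For a map this means that the cokernel has
$p$-torsion. On a ring such as $R$ we write $\int$ for the coefficient of the
product of all the variables. By Poincar\'e duality, multiplication by $e$
degenerates at $p$ if and only if the form $(a,b)\mapsto\int abe$ does. All
implied constants are absolute.

\section{How torsion is detected}\label{sec:parity}

In this section we translate the problem into the language of parity sheaves.
The following facts are in \cite[\S2, \S4.1]{JMW}. We use coefficients in
$\ZM_p$. Parity complexes have free stalks and costalks. For each $w$ there is a
unique indecomposable parity complex $\EC_w$ supported on $\ov{X}_w$ and
extending $\ZM_p[\ell(w)]$, and every parity complex is a sum of shifts of
these. The same holds on an open union of cells. The complex $\EC_w$ stays
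indecomposable on reduction modulo $p$, and on restriction to an open union of
cells containing $X_w$. Convolution preserves parity complexes.

The complex $\EC_w\otimes\QM_p$ is a sum of shifts of the complexes
$\ic_x = \ic(\ov{X}_x,\QM_p)$. We call $p$ \emph{exceptional} for a pair $x<w$
if a shift of $\ic_x$ occurs in it.

\begin{lem}\label{lem:exc}
Let $x<w$. Then $p$ is a torsion prime of $(z,w)$ for some $x\le z<w$ if and
only if $p$ is exceptional for $(z,w)$ for some $x\le z<w$.
\end{lem}

\begin{proof}
We restrict all complexes to the open union of the cells $X_z$ with $z\ge x$.
Suppose that $\ic(\ov{X}_w,\ZM_p)$ has free stalks and costalks. They satisfy
parity vanishing, because those of $\ic_w$ do. The endomorphism ring of the
complex is $\ZM_p$, so it is isomorphic to $\EC_w$, and
$\EC_w\otimes\QM_p=\ic_w$. Conversely, suppose that $\EC_w\otimes\QM_p=\ic_w$.
The stalks and costalks of $\EC_w$ are free, so they satisfy the degree bounds
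which characterise $\ic(\ov{X}_w,\ZM_p)$. Hence this complex is $\EC_w$ and has
no torsion.
\end{proof}

Let $i$ be the inclusion of $X_x$. For a parity complex $\FC$ consider the
natural map
\[
\iota_x(\FC) : H^*(i^!\FC)_x \to H^*(i^*\FC)_x .
\]
Over a field, its rank is the number of indecomposable summands of $\FC$ with
support $\ov{X}_x$ \cite[\S3.1]{JMW}.

\begin{lem}\label{lem:iota}
The map $\iota_x(\FC)$ degenerates at $p$ if and only if $p$ is exceptional for
a pair $(x,y)$ such that a shift of $\EC_y$ is a summand of $\FC$.
\end{lem}

\begin{proof}
We may assume that $\FC=\EC_y$. If $y=x$ the map is an isomorphism. If $y\ne x$
it vanishes modulo $p$, and its rank over $\QM_p$ is the number of shifts of
$\ic_x$ in $\EC_y\otimes\QM_p$.
\end{proof}

\section{Grids}\label{sec:grids}

A \emph{grid} is a finite set of positions in a matrix, called \emph{sites},
together with a vector space $V_v$ of dimension at least $2$ for each site $v$.
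We draw a horizontal arrow $u\to v$ if $v$ is the next site to the right of $u$
in its row, and a vertical arrow $u\to v$ if $v$ is the next site below $u$ in
its column. Let $L_v\subset V_v$ be the tautological line on $\PM(V_v)$, and put
\[
F = \prod_v \PM(V_v), \qquad \NC = \bigoplus_{u\to v}\Hom(V_u/L_u,L_v).
\]
Thus $\NC$ is a vector bundle on $F$. Let $N=\sum\dim V_v$.

\begin{prop}\label{prop:grid}
Suppose that multiplication by the Euler class of $\NC$ on $H^*(F,\ZM)$
degenerates at $p$. Then $p$ is exceptional for a pair $x<y$ in the flag
variety of $GL_N$ with $\ell(y)-\ell(x)\le\dim F+\rk\NC$.
\end{prop}

The rest of this section is the proof. Let $G=GL(\bigoplus V_v)$, and choose an
ordered basis of each $V_v$. Reading the sites row by row gives one ordering of
the resulting basis of $\bigoplus V_v$, and reading them column by column gives
another. Let $B_1$ and $B_2$ be the corresponding Borel subgroups of upper
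triangular matrices. We regard $B_1\times B_2$-orbits in $G$ as Schubert cells
in $G/B_2$.

Let $K=\prod GL(V_v)$, and let $P\subset K$ be the stabiliser of the point of
$F$ given by the first basis vectors. So $F=K/P$. We define the following
subgroups using rows, and those with index $2$ in the same way using columns.
\begin{itemize}
\item $R_1=PB_1$ and $Q_1=KB_1$.
\item $P_1\supset Q_1$ is the parabolic subgroup with one Levi block for each
row.
\item $N_1 = 1+\bigoplus\Hom(V_u,V_v)$, summed over all $u$ to the left of $v$
in the same row. Thus $Q_1\times N_1\to P_1$ is an open embedding.
\item $R_1$ has two Levi blocks $L_v$ and $V_v/L_v$ at each site. For every
horizontal arrow $u\to v$, merge the adjacent blocks $V_u/L_u$ and $L_v$. This
gives a parabolic subgroup $M_1$ with $R_1\subset M_1\subset P_1$.
\end{itemize}
No block is merged twice. Hence $K\cap M_i=P$ and
$N_i\cap M_i=1+\mathfrak{u}_i$, where $\mathfrak{u}_1$ and $\mathfrak{u}_2$ are
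the horizontal and vertical parts of the fibre of $\NC$ at the base point.
A central cocharacter of $K$ contracts $N_i$ and normalises $M_i$. So, for
$n\in N_i$ and $k\in K$,
\begin{equation}\label{eq:NK}
nk\in M_i \iff n\in 1+\mathfrak{u}_i \text{ and } k\in P .
\end{equation}
Let $\Omega=P_1P_2$, a locally closed subvariety of $G$.

\begin{lem}\label{lem:coset}
Let $H_i$ be parabolic subgroups with $B_i\subset H_i\subset P_i$, and let
$p_i\in P_i$. Then $p_1p_2\in H_1H_2$ if and only if there is $k\in K$ with
$p_1k\in H_1$ and $k^{-1}p_2\in H_2$. Moreover $H_1H_2$ is closed in $\Omega$.
\end{lem}

\begin{proof}
The Lie algebra of $P_1\cap P_2$ is the sum of the spaces $\Hom(V_v,V_u)$ with
$u$ weakly above and weakly to the left of $v$. If $u\ne v$ then $u$ precedes
$v$ in both orderings. Hence $P_1\cap P_2=K\cdot(B_1\cap B_2)$. If
$p_1p_2=h_1h_2$, write $p_1^{-1}h_1=p_2h_2^{-1}=kb$ with $b\in B_1\cap B_2$.
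Then $p_1k=h_1b^{-1}$ and $k^{-1}p_2=bh_2$. The converse is clear.

The condition on $k$ is closed, and depends only on the image of $k$ in the
projective variety $K/(K\cap B_1)=K/(K\cap B_2)$. So the preimage of $H_1H_2$
under the smooth surjection $P_1\times P_2\to\Omega$ is closed.
\end{proof}

Consider the proper $Q_1\times Q_2$-equivariant map
\[
f : Z = Q_1\times_{R_1}M_1M_2\times_{R_2}Q_2 \to \Omega .
\]
The $M_1\times M_2$-equivariant parity sheaf supported on the closure of the
double coset $M_1M_2$ restricts on $\Omega$ to a shifted constant sheaf on
$M_1M_2$, by Lemma \ref{lem:coset}. Convolve it over $R_1$ and $R_2$ with the
constant sheaves on $Q_1$ and $Q_2$. After a shift we obtain a parity complex
$\FC$, supported on $\ov\Omega$, with $\FC|_\Omega=Rf_*\ZM_p$.

Let $\Sigma=N_1\times N_2$, mapped to $\Omega$ by multiplication. The map
$Q_1\times\Sigma\times Q_2\to\Omega$ is smooth. By Lemma \ref{lem:coset},
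$n_1n_2\in Q_1Q_2$ only if $n_1=n_2=1$. So $\Sigma$ serves as a transverse
slice to the closed double coset $Q_1Q_2$ in $\Omega$.

\begin{lem}\label{lem:bundle}
The space $Z\times_\Omega\Sigma$ is the total space of $\NC$, and the fibre
over $(1,1)$ is the zero section.
\end{lem}

\begin{proof}
We have $Q_i/R_i=K/P$. A point of $Z$ over $n_1n_2$ is therefore a pair
$(k_1P,k_2P)$ with $(k_1^{-1}n_1)(n_2k_2)\in M_1M_2$. By Lemma \ref{lem:coset}
this says that $k_1^{-1}n_1k\in M_1$ and $k^{-1}n_2k_2\in M_2$ for some
$k\in K$. By \eqref{eq:NK} it is equivalent to
\[
k_1P=kP=k_2P \quad\text{and}\quad k^{-1}n_ik\in 1+\mathfrak{u}_i \quad (i=1,2).
\]
These conditions describe
$K\times_P(\mathfrak{u}_1\oplus\mathfrak{u}_2)=\NC$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grid}]
Let $x$ index the open Schubert cell of $Q_1Q_2$. By base change and Lemma
\ref{lem:bundle}, $\iota_x(\FC)$ is the map $H^*(\NC,\NC\setminus F)\to H^*(F)$
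with coefficients in $\ZM_p$. Under the Thom isomorphism this is multiplication
by the Euler class. By Lemma \ref{lem:iota}, $p$ is exceptional for a pair
$(x,y)$ with $X_y$ in the support of $\FC$. The number $\ell(y)-\ell(x)$ is at
most the dimension of the support of $\FC|_\Sigma$, and this support is the
image of the total space of $\NC$.
\end{proof}

\begin{ex}
Take a full $2\times2$ grid with all $V_v=\CM^2$. Then $F=(\PM^1)^4$ and the
Euler class is $(x_1+x_2)(x_1+x_3)(x_2+x_4)(x_3+x_4)=2x_1x_2x_3x_4$. We recover
the existence of $2$-torsion for $GL_8$.
\end{ex}

\section{The Euler class}\label{sec:euler}

We now choose a grid adapted to the forms $\lambda_1,\dots,\lambda_m$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypothesis implies that $\lambda_1\cdots\lambda_m\ne0$, so $m\le n$. Take a
row for each variable and, below these, a row for each form. Write each
$\lambda_i$ as a sum of $r_i$ variables, with repetitions. For each occurrence
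of a variable $x_j$ in a form $\lambda_i$ take a new column with two sites: one
with space $\CM^2$ in the row of $x_j$, and one with space $\CM^{r_i}$ in the
row of $\lambda_i$. The columns may be put in any order. Then
\begin{gather*}
N=\sum r_i(r_i+2)\le d, \qquad \dim F=\sum r_i^2,\\
\rk\NC=\Big(\sum r_i-n\Big)+\sum(r_i-1)^2+\sum r_i=\sum r_i^2+m-n .
\end{gather*}
In particular $\dim F+\rk\NC\le d$. By Proposition \ref{prop:grid} and Lemma
\ref{lem:exc}, it is enough to show that the form $\int_F ab\,e(\NC)$
degenerates at $p$.

Let $h_v$ be the hyperplane class of $\PM(V_v)$. Up to sign, an arrow $u\to v$
contributes to $e(\NC)$ the factor $\sum h_u^ah_v^b$, summed over
$a+b=\dim V_u-1$. For a vertical arrow this is $h_u+h_v$. For a horizontal
arrow it is the class of the diagonal in $\PM(V_u)\times\PM(V_v)$. So the
horizontal arrows together give the class of the subvariety
\[
F'=(\PM^1)^n\times\prod_i\PM^{r_i-1}\subset F
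\]
on which all points in each row agree. Restriction $H^*(F)\to H^*(F')$ is
surjective. Over any field, our form thus has the same rank as the form
\begin{equation}\label{eq:form}
\int_{F'}ab\,\prod_i\prod_{y\in\lambda_i}(z_i+y)
\end{equation}
on $H^*(F')$. Here $z_i$ is the hyperplane class of $\PM^{r_i-1}$, and $y$ runs
over the $r_i$ variables of $\lambda_i$, with repetitions.

Extend scalars to $\ZM_p$. The ring $H^*(F')$ is the tensor product over $R$ of
the modules $R[z_i]/(z_i^{r_i})$, and \eqref{eq:form} is obtained by applying
$\int$ to the tensor product of the $R$-valued forms
\[
\langle z_i^a,z_i^b\rangle=e_{a+b+1}(y : y\in\lambda_i),
\]
where $e_j$ is the elementary symmetric polynomial. Since $y^2=0$ for each
variable and $p>r_i$, we have $e_j=\lambda_i^j/j!$ for $j\le r_i$. So
$\langle1,1\rangle=\lambda_i$, and the elements
\[
z_i^a-\frac{\lambda_i^a}{(a+1)!}\qquad(1\le a<r_i)
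\]
span an $R$-module which is complementary and orthogonal to $R\cdot1$. It
follows that $R$, with the form $\int ab\,\lambda_1\cdots\lambda_m$, is an
orthogonal direct summand of \eqref{eq:form}. This summand degenerates at $p$,
and hence so does the whole form.
\end{proof}

\section{Addition chains}\label{sec:chains}

A large coefficient in a linear form is expensive in Theorem \ref{thm:main}. In
this section we show that large coefficients of one distinguished variable $t$
can be simulated cheaply.

An \emph{addition chain} of length $q$ is a sequence $1=n_0,n_1,\dots,n_q$ in
which $n_j=n_{j'}+n_{j''}$ for some $j',j''<j$. To such a chain we attach
variables $t_0,\dots,t_q$ of square zero, and the product of $q$ forms of
weight $3$
\[
\Gamma=\prod_{j=1}^q(t_j+t_{j'}+t_{j''}).
\]

\begin{lem}\label{lem:curve}
Let $\phi:R[t_0,\dots,t_q]/(t_j^2)\to R[t]/(t^2)$ be the $R$-algebra map with
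$\phi(t_j)=n_jt$. Then $\int g\Gamma=\int\phi(g)$ for all $g$. Consequently
multiplication by $e\Gamma$ degenerates at $p$ if and only if multiplication by
$\phi(e)$ does.
\end{lem}

\begin{proof}
For the formula we may take $R=\ZM$, and for degree reasons $g=t_j$. We use
induction on $q$. The variable $t_q$ appears only in the last factor of
$\Gamma$. Let $\Gamma'$ be the product of the others. If $j<q$ then
$\int t_j\Gamma=\int t_j\Gamma'=n_j$. Also
$\int t_q\Gamma=\int(t_{q'}+t_{q''})\Gamma'=n_q$. This proves the formula. It
shows that the form $\int abe\Gamma$ is the pullback of the form
$\int ab\,\phi(e)$ under the surjection $\phi$.
\end{proof}

The factor $\log\log p$ in our results comes from the following fact: about
$\log B$ numbers of $B$ bits can be computed together at little more than the
cost of one.

\begin{lem}[Yao \cite{Yao}]\label{lem:yao}
Let $B\ge4$ be an integer. Any $k$ positive integers less than $2^B$ lie in a
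common addition chain of length $O(B+kB/\log B)$.
\end{lem}

\begin{proof}
First compute $2,4,\dots,2^{B-1}$. Put $w=\lfloor\frac12\log_2B\rfloor$ and write
one of the integers in base $2^w$. For $0<j<2^w$ let $A_j$ be the sum of the
powers of $2^w$ at which the digit is $j$. The $A_j$ take at most
$\lceil B/w\rceil$ additions in total. The integer equals
$\sum_j(A_j+A_{j+1}+\cdots)$, which takes at most $2^{w+1}$ more. (Additions of
zero are omitted.)
\end{proof}

\section{A family of surfaces}\label{sec:surfaces}

Let $k\ge2$, and let $a_i,b_i$ ($1\le i\le k$) and $c$ be positive integers. In
the $2k+3$ variables $t,s,u,z_i,w_i$ of square zero consider the product of
$2k+1$ linear forms
\begin{equation}\label{eq:e}
e=H\cdot\prod_{i=1}^k(z_i+a_it+s+u)(w_i+z_i+b_it),\qquad H=ct+\sum_iw_i .
\end{equation}
We compute the discriminant of the quadratic form $\int\xi^2e$ on linear forms
$\xi$. Put
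\begin{gather*}
\eta=\tfrac12\Big(c+\sum(a_i+b_i)\Big),\qquad
\beta_i=\frac{b_i}{k-1},\qquad \gamma_i=a_i+\beta_i,\\
\delta_i=\eta+(k-3)a_i-\beta_i,\qquad S_j=\sum_i\gamma_i^j/\delta_i .
\end{gather*}

\begin{lem}\label{lem:disc}
Suppose that $2$, $k-1$, $\eta$ and all $b_i$ and $\delta_i$ are units in
$\ZM_p$. Up to a unit in $\ZM_p$, the discriminant is
\[
\Delta=S_0\Big(\eta+\sum\beta_i+S_2\Big)-(k+S_1)^2 .
\]
\end{lem}

\begin{proof}
We use one identity. If $z^2=0$ and $\alpha$ does not involve $z$, then
\begin{equation}\label{eq:blowup}
\text{the coefficient of $z$ in }(\alpha-z)^j(z+\alpha)
\text{ is }(1-j)\alpha^j .
\end{equation}
(Geometrically, $\alpha-z$ is the exceptional divisor of a blow-up.) Put
\[
\alpha_i=a_it+s+u,\qquad E_i=\alpha_i-z_i,\qquad F_i=z_i+b_it-w_i .
\]
Then $t,s,u,E_i,F_i$ is a $\ZM$-basis of the linear forms, and
$H=H_0-\sum(E_i+F_i)$ with $H_0=2\eta t+k(s+u)$. Write
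\[
\xi=\xi_0+\sum(\varepsilon_iE_i+\varphi_iF_i),\qquad
\xi_0=\tau t+\sigma_1s+\sigma_2u,\qquad\sigma=\sigma_1+\sigma_2 .
\]
We expand the cubic $H\xi^2$ and eliminate first the $w_i$ and then the $z_i$.
By \eqref{eq:blowup} this amounts to the successive substitutions
\[
(F_i,F_i^2,F_i^3)\mapsto(0,\,-2b_itz_i,\,0),\qquad
(E_i,E_i^2,E_i^3)\mapsto(0,\,-\alpha_i^2,\,-2\alpha_i^3),
\]
after which we take the coefficient of $tsu$. Note that
$\alpha_i^2=2(a_its+a_itu+su)$ and $\alpha_i^3=6a_itsu$. There are three kinds of
non-zero terms.

The term $H_0\xi_0^2$ gives
$\eta\sigma^2-\eta(\sigma_1-\sigma_2)^2+2k\tau\sigma$.

The terms
$E_i^2(\varepsilon_i^2H_0-2\varepsilon_i\xi_0)-\varepsilon_i^2E_i^3$ give
\[
-4\big(\eta+(k-3)a_i\big)\varepsilon_i^2+4\varepsilon_i(\tau+a_i\sigma).
\]

Finally there are the terms $F_i^2(\varphi_i^2\ov H-2\varphi_i\ov\xi)$, where
the bar means that $F_i$ is omitted. Since $z_i=\alpha_i-E_i$, the product
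$tz_i\ov\xi$ evaluates to $\sigma+2\varepsilon_i$, and likewise $tz_i\ov H$
evaluates to $2k-2$. These terms therefore give
\[
-4(k-1)b_i\varphi_i^2+4b_i\varphi_i(\sigma+2\varepsilon_i).
\]

Completing the square in $\varphi_i$ leaves
$\beta_i(\sigma+2\varepsilon_i)^2$. The terms containing $\varepsilon_i$ are then
$-4\delta_i\varepsilon_i^2+4\varepsilon_i(\tau+\gamma_i\sigma)$, and completing
the square in $\varepsilon_i$ leaves $(\tau+\gamma_i\sigma)^2/\delta_i$. So over
$\ZM_p$ our form is the orthogonal sum of a diagonal form with unit entries
$-\eta$, $-4(k-1)b_i$, $-4\delta_i$ and the binary form
\[
\Big(\eta+\sum\beta_i\Big)\sigma^2+2k\tau\sigma
+\sum_i\frac{(\tau+\gamma_i\sigma)^2}{\delta_i}.
\]
The determinant of the latter is $\Delta$.
\end{proof}

The denominators $\delta_i$ and the numerators $\gamma_i$ can be varied
independently. This lets us reach any residue modulo $p$ with parameters much
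smaller than $p$.

\begin{prop}\label{prop:params}
Let $p$ be a large prime, $\nu=\lceil\log\log p\rceil$ and $k=8\nu$. There are
positive integers $a_i,b_i,c\le p^{2/\nu}$ such that multiplication by the
class \eqref{eq:e} degenerates at $p$.
\end{prop}

\begin{proof}
For an integer $M$ with $p^{1/\nu}\le M\le p^{1/\nu}+\nu$ put
\[
g=M\,\nu!,\qquad Q=k^2g,\qquad q_j=Q+j\,\nu!+1\quad(1\le j\le\nu),\qquad
\kappa=k-2 .
\]
As $p$ is large, $M$ exceeds any fixed power of $\nu!$. In particular
$q_j\le2Q$ and $2\kappa Q\le p^{2/\nu}<p$. The $q_j$ are pairwise coprime: a
common prime factor of two of them would divide $\nu!$, whereas
$q_j\equiv1\pmod{\nu!}$. Their product $\Pi$ is at least $2p$.

Let $U=\sum1/q_j$. This is $f'(Q)/f(Q)$ for the polynomial
$f(X)=\prod(X+j\,\nu!+1)$. Modulo $p$ the derivative $f'$ has at most $\nu-1$
roots, and there are at least $\nu$ choices of $M$, giving distinct residues
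$Q$. We fix $M$ so that $U$ is a unit in $\ZM_p$.

Now let $m_1,\dots,m_\nu$ be any integers with $0\le m_j\le(\nu+1)q_j$. Write
$m_j=y_{j1}^2+\dots+y_{j4}^2$ by Lagrange's theorem. Since
$2(\nu+1)Q\le g^2/4$, we have $|y_{jl}|\le g/2$. Let the $k$ indices $i$
correspond to the triples $(j,l,\pm)$, and with $y=\pm y_{jl}$ define
\[
a_i=g+y+j\,\nu!+1,\qquad\beta_i=\kappa(g+y)-a_i,\qquad b_i=(k-1)\beta_i .
\]
Finally let $c=2\kappa Q-\sum(a_i+b_i)$. We have $a_i>0$, and $\beta_i>0$
because $(\kappa-1)g/2>\nu\cdot\nu!+1$. Also
$\sum(a_i+b_i)\le(k-1)\sum(a_i+\beta_i)=k(k-1)\kappa g<\kappa Q$. So all $a_i$,
$b_i$ and $c$ are positive and at most $2\kappa Q$. By construction
\[
\eta=\kappa Q,\qquad\gamma_i=\kappa(g+y),\qquad
\delta_i=\eta+\kappa a_i-\gamma_i=\kappa q_j .
\]
The numbers which Lemma \ref{lem:disc} requires to be units are positive
integers less than $p$. The terms linear in $y$ cancel in pairs, so
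$\sum\beta_i$ does not depend on the $m_j$, and
\[
S_0=\frac{8U}{\kappa},\qquad S_1=8gU,\qquad
S_2=8\kappa g^2U+2\kappa\sum_j\frac{m_j}{q_j}.
\]
Hence
\[
\Delta=\Delta_0+16U\sum_j\frac{m_j}{q_j},
\]
where $\Delta_0\in\ZM_p$ does not depend on the $m_j$.

Let $n$ be an integer with $\nu\Pi\le n<(\nu+1)\Pi$. By the Chinese remainder
theorem there are $0\le m_j<q_j$ for $j\ge2$, and an integer $m_1$, with
$\sum m_j/q_j=n/\Pi$. Necessarily $0<m_1<(\nu+1)q_1$, so this choice is allowed.
Since $\Pi\ge2p$, at least two values of $n$ give $\Delta\equiv0\pmod p$, and at
most one gives $\Delta=0$. For one of them the discriminant is therefore
non-zero and divisible by $p$. So multiplication by $e$ degenerates at $p$ on
linear forms, and hence on the whole graded ring.
\end{proof}

\section{Counting torsion primes}\label{sec:count}

We turn to upper bounds. We first reduce the rank, as in \cite{Woo}. We include
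the argument because we also need it for $\Gr_G$.

\begin{lem}\label{lem:levi}
Let $x\le w$ index cells in $G/B$ (resp.\ $\Gr_G$), and let
$d=\ell(w)-\ell(x)$. There is a Levi subgroup $M\supset T$ of semisimple rank at
most $d$ such that $\Sigma_{x,w}$ is equal to the slice between the same two
fixed points in a copy of the flag variety of $M$ (resp.\ in $\Gr_M$).
\end{lem}

\begin{proof}
Choose a chain $x=x_0<\dots<x_d=w$. The points $x_{i-1}$ and $x_i$ are joined by
a curve on which $T$ acts through a root, and which lies in $X_{x_i}$ apart from
the point $x_{i-1}$. Let $S\subset T$ be the identity component of the common
kernel of these $d$ roots, and let $M$ be its centraliser. The fixed locus of
$S$ is a disjoint union of flag varieties of $M$ (resp.\ is $\Gr_M$). Each of its
cells is contained in the cell of $G$ with the same $T$-fixed point, and the same
is true of opposite cells. So its cells and opposite cells are exactly its
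intersections with those of $G$.

Our curves are fixed by $S$. Hence the $x_i$ lie in one component of the fixed
locus, and form a strictly increasing chain there. The slice for $M$ is thus a
closed subvariety of $\Sigma_{x,w}$ of dimension at least $d$. As
$\Sigma_{x,w}$ is irreducible of dimension $d$, the two are equal.
\end{proof}

The point of the next estimate is that $d$, and not the length of $w$, appears
in the exponent.

\begin{prop}\label{prop:count}
Let $w$ be an element of length $L$ in a finite or affine Weyl group. The pairs
$(x,w)$ with $\ell(w)-\ell(x)\le d$ have $O((L+1)^{3d+2})$ torsion primes in
total.
\end{prop}

\begin{proof}
Fix a reduced expression for $w$, with Bott--Samelson resolution
$f:Z\to\ov{X}_w$. If $\ell(x)\ge L-d$, a subexpression with product $x$ omits at
most $d$ letters. There are at most $(L+1)^d$ such subexpressions, and hence at
most $(L+1)^d$ such $x$. By Lemma \ref{lem:exc} it is enough to show, for each
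$x$, that $O(m^2L^2)$ primes are exceptional for $(x,w)$, where $m$ is the number
of subexpressions with product $x$.

Let $F=f^{-1}(x)$ and $\widetilde\Sigma=f^{-1}(\Sigma_{x,w})$. Then
$\widetilde\Sigma$ is smooth, and $F$ is paved by $m$ affine spaces. The complex
$Rf_*\ZM_p$ is parity and has a shift of $\EC_w$ as a summand. Its map $\iota_x$
is the intersection form on $H_*(F)$ coming from $F\subset\widetilde\Sigma$
\cite[\S3.1, \S4.1]{JMW}. By Lemma \ref{lem:iota}, this form degenerates at
every exceptional prime. We compute it by localisation.

Let $\CM^*$ act so that each simple root has weight one. The fixed points in $Z$
are the subexpressions. The tangent weights are heights of roots obtained from
simple roots by at most $L$ simple reflections. Cartan integers are at most $4$
in absolute value, so these weights are non-zero integers of absolute value at
most $5^L$. Put $\Theta=5^{L^2}$.

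The square-free monomials in the classes of the $L$ standard divisors span
$H^*(Z)$. Their restrictions span $H^*(F,\QM)$. Indeed, the open subset
$X_x\times\widetilde\Sigma$ of $Z$ is smooth and has the same cohomology as the
projective variety $F$. Its cohomology is therefore pure, and so comes from $Z$
\cite[Corollaire 3.2.17]{De}. Choose $m$ monomials which give a basis of
$H^*(F,\QM)$, and regard them as equivariant classes. Let $A$ be the $m\times m$
matrix whose rows are their values at the fixed points of $F$, with the
equivariant parameter set to $1$. It has integer entries bounded by $\Theta$, and
$\det A\ne0$ by the localisation theorem.

The integral equivariant cohomology of $F$ is free over that of a point.
The matrix expressing our monomials in a homogeneous basis of it has as
determinant an integer, which divides $\det A$. So if $p\nmid\det A$, the
monomials give a basis of $H^*(F,\ZM_p)$. Let $J$ be the diagonal matrix of the
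products of the tangent weights of $\widetilde\Sigma$ at the fixed points. Its
entries are also bounded by $\Theta$. In the dual basis of $H_*(F)$, the
localisation formula shows that the matrix of the intersection form is obtained
from
\[
(A^{-1})^{\mathrm{t}}\,J\,A^{-1}
\]
by keeping the entries in complementary degrees and replacing the others by
zero. Multiplying by $(\det A)^2$ gives an integer matrix with entries bounded by
$m\Theta(m!\,\Theta^m)^2$. Choose a non-zero minor of maximal size of this
matrix. Every exceptional prime divides this minor or $\det A$. Since
$m\le2^L$, both are at most $\exp(O(m^2L^2))$ in absolute value, and so they have
$O(m^2L^2)$ prime factors.
\end{proof}

\section{Proof of the growth theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
(1) Let $p$ be large, and take $\nu$, $k$, $a_i$, $b_i$ and $c$ from Proposition
\ref{prop:params}. These $2k+1=O(\log\log p)$ parameters have
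$O(\log p/\log\log p)$ bits each. By Lemma \ref{lem:yao} they lie in an addition
chain of length $q=O(\log p/\log\log p)$. In \eqref{eq:e} replace each of $a_it$,
$b_it$ and $ct$ by the corresponding variable $t_j$, and multiply by $\Gamma$. By
Lemma \ref{lem:curve}, multiplication by the resulting product of linear forms
degenerates at $p$. The weights of the forms are $3$, $4$ and $k+1$, all less
than $p$, and
\[
\sum r_i^2=9q+25k+(k+1)^2=O(\log p/\log\log p).
\]
By Theorem \ref{thm:main}, $p$ is a torsion prime of a Schubert singularity of
type $A$ whose dimension and rank are $O(\log p/\log\log p)$. This is at most $d$
when $p\le d^{cd}$, if the constant $c$ is small enough and $d$ is large. The
finitely many remaining primes occur once $d$ is large, by Polo's examples or
\cite[Theorem 1C.1]{GLTV}.

(2) By Lemma \ref{lem:levi} we need only consider root systems of rank at most
$d$. There are $\exp(O(d))$ of these. Each has Coxeter numbers $O(d)$, so its Weyl
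group has $d^{O(d)}$ elements, all of length $O(d^2)$. By Proposition
\ref{prop:count} each element contributes $d^{O(d)}$ primes.
\end{proof}

For Theorem \ref{thm:lusztig} we need four known results. Let $G$ be the complex
adjoint group dual to $\mathbf{G}$.
\begin{enumerate}
\item[(a)] \emph{Soergel's theorem} \cite{Soe}. Let $p>h$. For $x,y$ in the finite
Weyl group, the multiplicity of $L((p-1)\rho+y\rho)$ in the Weyl module of
highest weight $(p-1)\rho+x\rho$ is the total rank of the stalk of $\EC_y$ at
$x$. The value predicted by Lusztig's formula is $P_{x,y}(1)$.
\item[(b)] \emph{The Finkelberg--Mirkovi\'c equivalence}, proved by Bezrukavnikov
and Riche \cite[\S11]{BR}. Let $p>\max(h,31)$. The dominant weights in the orbit
of $0$ index the cells in the neutral component of $\Gr_G$, and
$(-1)^{\ell(\mu)}a_{\mu,\lambda}$ is the Euler characteristic of the stalk of
$\ic(\ov{X}_\lambda,\FM_p)$ at $\mu$. With rational coefficients the same
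expression gives the right hand side of \eqref{eq:lcf}. If
$\lambda=v\cdot0+p\zeta$ with $v$ in the finite Weyl group, then the fixed point
of $X_\lambda$ is a coweight conjugate to $\pm\zeta$.
\item[(c)] \emph{The geometric Steinberg formula} \cite{ABBGM,AR}. Let $M$ be an
adjoint group with Weyl group $W_M$. There are $|W_M|$ \emph{restricted} cells in
$\Gr_M$, each of dimension at most $\langle2\rho_M,\rho_M^\vee\rangle$. For every
cell $w$, with fixed point $\zeta$, there are a restricted cell $w_1$ and a
dominant coweight $\theta$ such that
\[
\ic_{w_1}*\ic^\theta\cong\ic_w,\qquad\ell(w)=\ell(w_1)+\dim\Gr_M^\theta .
\]
Here $\ic^\theta$ is the intersection cohomology complex, with coefficients in
$\QM_p$, of the spherical orbit $\Gr_M^\theta$. One has
$\max_\alpha\langle\alpha,\theta\rangle\le\max_\alpha\langle\alpha,\zeta\rangle$.
If $M=G$ and $w$ corresponds to $\lambda$ under (b), then
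$\lambda=\lambda_0-p\,w_0\theta$ with $\lambda_0$ a restricted weight.
\item[(d)] If $p$ is good for $M$, the spherical parity sheaves $\EC^\theta$
correspond modulo $p$ to the indecomposable tilting modules under the geometric
Satake equivalence \cite{MR}. If also
$\langle\alpha,\theta+\rho_M^\vee\rangle\le p$ for all roots $\alpha$, then the
tilting module is a Weyl module, and hence $\EC^\theta\otimes\QM_p=\ic^\theta$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:lusztig}]
\emph{Upper bound.} Let $p$ be large. By the previous proof and Lemma
\ref{lem:exc}, $p$ is exceptional for a pair $x<y$ in a symmetric group $S_N$,
where $N$ and $d=\ell(y)-\ell(x)$ are $O(\log p/\log\log p)$. The stalk of $\EC_y$
at $x$ has rank greater than $P_{x,y}(1)$. So for $SL_N$ the multiplicity in (a)
differs from its predicted value. By the translation principle we may move the
two weights, within their alcoves, to the orbit of $0$. The lengths of these
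alcoves differ by $d$, and they lie in Jantzen's region because $p\ge2N$. The
matrix of multiplicities is inverse to the unitriangular matrix
$(a_{\mu,\lambda})$. Our multiplicity thus depends only on the entries
$a_{\mu,\lambda}$ with both indices in the interval between the two alcoves. One
of these violates \eqref{eq:lcf}, and so $D(p)\le d$.

\emph{Lower bound.} Let $\mathcal{R}(d)$ be the set of torsion primes of pairs
$(x,w_1)$ with $w_1$ restricted and $\ell(w_1)-\ell(x)\le d$, in the affine
Grassmannians of all adjoint groups of rank at most $d$. There are $d^{O(d)}$
such $w_1$. The preimage of $\ov{X}_{w_1}$ in the affine flag variety is a
Schubert variety of dimension $O(d^3)$ with the same singularities. So
Proposition \ref{prop:count} gives $|\mathcal{R}(d)|\le d^{O(d)}$. We claim that
\begin{equation}\label{eq:claim}
D(p)>d\quad\text{whenever }p>31\text{ and }p\notin\mathcal{R}(d).
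\end{equation}
This suffices. Indeed, if $d=\lfloor c\log Y/\log\log Y\rfloor$ with $c$ small
enough, then $|\mathcal{R}(d)|\le\sqrt Y$ for large $Y$.

To prove \eqref{eq:claim}, let $h<p$ and let $\lambda$ be in Jantzen's region. We
show that $p$ is not a torsion prime of any pair $(\mu,\lambda)$ in $\Gr_G$ with
$\ell(\lambda)-\ell(\mu)\le d$. Given this, the reduction modulo $p$ of
$\ic(\ov{X}_\lambda,\ZM_p)$ agrees with $\ic(\ov{X}_\lambda,\FM_p)$ on the union
of the cells of codimension at most $d$, and has stalks of the same dimensions as
$\ic_\lambda$ there. By (b), \eqref{eq:lcf} then holds to depth $d$.

By Lemma \ref{lem:levi} we may replace $(\mu,\lambda)$ by a pair $(x,w)$ in
$\Gr_M$, for a Levi subgroup $M$ of semisimple rank at most $d$. We may also
replace $M$ by its adjoint quotient. Take $w_1$ and $\theta$ as in (c). If $M=G$,
Jantzen's condition gives $\langle\alpha,\theta\rangle\le p-h+1$ for all roots
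$\alpha$. If $M\ne G$, it gives
$\langle\alpha,\theta\rangle\le p-h+2$ by (b) and (c), and every simple factor of
$M$ has Coxeter number less than $h$. In both cases
$\langle\alpha,\theta+\rho_M^\vee\rangle\le p$, so (d) applies.

Consider the parity complex $\EC_{w_1}*\EC^\theta$. As
$p\notin\mathcal{R}(d)$, Lemma \ref{lem:exc} shows that
$\EC_{w_1}\otimes\QM_p$ is the sum of $\ic_{w_1}$ and a complex whose support has
dimension less than $\ell(w_1)-d$. By (c) and (d),
$(\EC_{w_1}*\EC^\theta)\otimes\QM_p$ is therefore the sum of $\ic_w$ and a complex
whose support has dimension less than $\ell(w)-d$. It follows that $\EC_w$ is a
summand of $\EC_{w_1}*\EC^\theta$, and that $p$ is not exceptional for any pair
$(z,w)$ with $\ell(w)-\ell(z)\le d$. By Lemma \ref{lem:exc}, $p$ is not a torsion
prime of $(x,w)$. This proves \eqref{eq:claim}.
\end{proof}

\end{document}
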